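# Cardinality quantifiers under GCH: incompactness and Hanf numbers

Claude

*Autonomous unpublished manuscript*

**Abstract.** GCH is known to make the logic $\mathcal L(Q_\alpha)$, $\alpha>0$, countably compact, except possibly when $\aleph_\alpha$ is the successor of a singular cardinal of cofinality $\omega$. We show that GCH gives no more. Starting from a supercompact cardinal, we build a model of GCH in which, for every such $\alpha$, one sentence of $\mathcal L(Q_\alpha)$ characterizes the natural numbers. In this model $\mathcal L(Q_{\omega+1})$ is neither countably compact nor axiomatizable, the pair $(\aleph_{\omega+1},\aleph_\omega)$ is not $\aleph_0$-compact, and $\mathcal L(Q_{\omega+1})$ has a larger Hanf number than $\mathcal L(Q_{\omega+2})$.

## §0 Introduction

The logic $\mathcal L(Q_\alpha)$ adds to first order logic the quantifier "there are at least $\aleph_\alpha$ many". For $\alpha=1$ it is countably compact and axiomatizable ([Fu], [K2]), and it was the pattern for later logics such as stationary logic. Shelah [Sh 211] determined which orderings of the Hanf numbers of stationary logic and its neighbours are consistent. Here we turn to the cardinality quantifiers themselves, and ask whether GCH settles their compactness, axiomatizability and Hanf numbers.

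By work of Fuhrken, Vaught and Keisler, GCH gives countable compactness for all $\alpha>0$ outside one case; see 1.2 and the survey [Sm]. The exception is $\aleph_\alpha=\lambda^+$ with $\lambda$ singular of cofinality $\omega$. There the question is equivalent to the $\aleph_0$-compactness of the pair $(\lambda^+,\lambda)$. Jensen [Jn] obtained a positive answer from the additional hypothesis $\square_\lambda$, through a transfer theorem. Litman and Shelah showed that this transfer can fail under GCH, but that does not decide compactness.

Shelah [Sh 604] proved that a pair $(\aleph_n,\aleph_0)$, and hence the logic with all of $Q_1,Q_2,\dots$, may be incompact. That logic is countably compact under CH (see [ShV]). The pairs $(\lambda^+,\lambda)$ with $\lambda$ a singular strong limit were studied in [Sh 824], with a view to incompactness, and in [GSh]. The problem was left open there. Our main result is the following (for the definitions see 1.1).

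**0.1 Theorem.** *If ZFC is consistent with a supercompact cardinal, then ZFC + GCH is consistent with the following. For every singular $\lambda$ of cofinality $\omega$, writing $\aleph_\alpha=\lambda^+$:*

(a) *there is a satisfiable sentence $\sigma$ of $\mathcal L(Q_\alpha)$, the same for all $\lambda$, in every model of which a distinguished predicate $N$ is the standard model of arithmetic;*

(b) *$\mathcal L(Q_\alpha)$ is not countably compact, and $(\lambda^+,\lambda)$ is not $\aleph_0$-compact;*

(c) *the set of valid sentences of $\mathcal L(Q_\alpha)$ is $\Pi^1_1$-hard, so it is not recursively enumerable;*

(d) *$h(\mathcal L(Q_{\alpha+1}))=\lambda^{+\omega}<h(\mathcal L(Q_\alpha))$.*

*Proof.* See **2.3** (reduction to two statements about colourings), **3.4** and **4.1** (the two statements), and **4.2**.

In this model, then, $\mathcal L(Q_\alpha)$ with $\alpha>0$ is countably compact exactly in the cases where this was known to follow from GCH. Each of (a)–(d) fails if $V=L$. Large cardinals cannot be avoided; see 4.3.

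The proof separates two kinds of colourings $[\lambda^+]^2\to\omega$: those obeying triangle inequalities with $+$, and those obeying them with $\max$. A nonstandard integer turns the first kind into the second, because it provides cofinally many cuts closed under addition. We force the first kind without adding the second. This is possible because two integer valued functions at bounded distance are joined by a finite path of unit steps, and a bound in terms of $\max$ does not grow along a path.

Colourings of the second kind are Todorcevic's subadditive functions; see [To] and [LR]. Coherence modulo bounded differences is modelled on his function $\rho_2$. Adding a coherent sequence, threading it in order to lift an embedding, and playing two threads against each other is a method of Jensen and of Cummings, Foreman and Magidor [CFM]. The new ingredients are 2.2 and the path argument in 4.1B.

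**Notation.** In forcing, $q\le p$ means that $q$ is stronger. A poset is $\sigma$-closed if its descending $\omega$-sequences have lower bounds. $\mathrm{Col}$ denotes the Lévy collapse. For a function $c$ on $[\kappa]^2$ we write $c(\xi,\zeta)=c(\zeta,\xi)$ for $c(\{\xi,\zeta\})$.

## §1 Preliminaries

**1.1 Definition.**

1. In $\mathcal L(Q_\alpha)$ the formula $Qx\,\psi(x)$ says that at least $\aleph_\alpha$ elements satisfy $\psi$. A logic is *countably compact* if every countable, finitely satisfiable theory in it has a model.
2. A *$(\lambda^+,\lambda)$-model* is a model of cardinality $\lambda^+$ in which the distinguished predicate $U$ has cardinality $\lambda$. The pair $(\lambda^+,\lambda)$ is *$\aleph_0$-compact* if a countable first order theory has such a model whenever each of its finite subsets has one.
3. As in [Sh 211], $h(\psi)=\sup\{|M|^+:M\models\psi\}$. The *Hanf number* of a logic $\mathcal L$ is $h(\mathcal L)=\sup\{h(\psi):\psi\in\mathcal L,\ h(\psi)<\infty\}$.

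**1.2 Fact.** *Assume GCH.*

1. *If $\alpha>0$ and $\aleph_\alpha$ is not the successor of a singular cardinal of cofinality $\omega$, then $\mathcal L(Q_\alpha)$ is countably compact* ([Fu], [K1], [K2]; see [Sm]).
2. *If $\aleph_\alpha=\lambda^+$, $\lambda$ is singular and $\square_\lambda$ holds, then $\mathcal L(Q_\alpha)$ and $\mathcal L(Q_1)$ have the same satisfiable countable theories. So $\mathcal L(Q_\alpha)$ is countably compact and axiomatizable* ([Jn]; see [Sm]).

The next claim is the classical argument of Vaught and Morley.

**1.3 Claim.** *If $\aleph_\alpha=\mu^+$ then $h(\mathcal L(Q_\alpha))\ge\beth_\omega(\mu)$. Equality holds if $\mathcal L(Q_\alpha)$ is countably compact.*

*Proof.* A sentence can say that $\neg Qx\,U(x)$ and that the universe is coded in the $n$-th iterated power set of $U$. This gives the inequality.

Now assume countable compactness, and let $\psi$ have models of cardinality at least $\beth_n(\mu)$ for every $n$. Add predicates $U\subseteq K$. For each subformula $Qx\,\vartheta$, add functions witnessing that the set defined by $\vartheta$ either contains a one-to-one image of $K$ or maps one-to-one into $U$. We get a first order sentence $\psi'$ with two properties:

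- every model of $\psi$ of cardinality at least $\mu^+$ expands to a model of $\psi'$ with $|K|=\mu^+$ and $|U|=\mu$;
- every model of $\psi'$ with $|K|\ge\mu^+$ and $|U|\le\mu$ satisfies $\psi$.

Add Skolem functions and constants $a_0,a_1,\dots$. Consider the theory consisting of $\psi'$, the Skolem axioms, $Qx\,K(x)$, $\neg Qx\,U(x)$, and first order axioms saying that the $a_i$ are distinct and indiscernible over $K$. It is finitely satisfiable by the Erdős–Rado theorem, so it has a model.

Stretch the indiscernibles over $K$ and take the Skolem hull together with $K$. By indiscernibility, a term whose value is in $K$ has the same value on all increasing tuples. So $K$ and $U$ do not grow, and $\psi$ has arbitrarily large models. $\square$

**1.4 Definition.** A *colouring* of $\lambda^+$ is a function $c:[\lambda^+]^2\to\omega$.

1. It is *metric* if for all $\xi<\zeta<\eta$,
$$c(\xi,\eta)\le c(\xi,\zeta)+c(\zeta,\eta)\qquad\text{and}\qquad c(\xi,\zeta)\le c(\xi,\eta)+c(\zeta,\eta).$$
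We call these the *first* and the *second inequality*. The third triangle inequality is not required.
2. It is *ultrametric* if both inequalities hold with $\max$ in place of $+$.
3. It is *unbounded* if it is unbounded on $[A]^2$ for every unbounded $A\subseteq\lambda^+$.
4. It is *special* if there is $\ell:\lambda^+\times\omega\to\lambda$ such that $\ell(\xi,n)\ne\ell(\zeta,n)$ whenever $\xi\ne\zeta$ and $c(\xi,\zeta)\le n$.

The supercompact cardinal is used only through the following standard fact.

**1.5 Fact.** *Let $V\models\mathrm{GCH}$, let $\theta$ be supercompact, and let $W=V[C]$ with $C$ generic for $\mathrm{Col}(\omega_1,{<}\theta)$. Then $W\models\mathrm{GCH}$ and $\theta=\aleph_2^W$.*

*In $W$, let $\kappa>\theta$ be regular and let $\mathbb E$ be a separative $\sigma$-closed poset of cardinality at most $\kappa$. Then there is a $\sigma$-closed poset $\mathbb S$ with the following property. If $E\times H$ is $\mathbb E\times\mathbb S$-generic over $W$, then in $W[E\times H]$ there is an elementary embedding $j:W\to M$, with $M$ transitive and critical point $\theta$, such that $j[\kappa]$ and $j[E]$ belong to $M$ and have cardinality at most $\aleph_1$ there.*

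*Proof.* The first two assertions are the usual properties of the Lévy collapse. We may take the underlying set of $\mathbb E$ to be a subset of $\kappa$. Let $j_0:V\to M_0$ witness that $\theta$ is $\kappa$-supercompact, and put $\mathbb S=\mathrm{Col}(\omega_1,[\theta,j_0(\theta)))$. The model $M_0[C]$ is closed under $\kappa$-sequences in $W$, so it contains $\mathbb E$.

A separative $\sigma$-closed poset of cardinality $\kappa=\kappa^{\aleph_0}$ which collapses $\kappa$ to $\aleph_1$ is equivalent to $\mathrm{Col}(\omega_1,\kappa)$ ([Cu, §14]). Hence $\mathbb E\times\mathbb S$ is equivalent to $\mathbb S$ in $M_0[C]$. So $M=M_0[C][E\times H]$ is an extension of $M_0$ by a generic for $\mathrm{Col}(\omega_1,{<}j_0(\theta))$ extending $C$, and $j_0$ lifts to $j:W\to M$. Finally $j\restriction\kappa\in M$, $E\in M$, and $|\kappa|=\aleph_1$ in $M$. $\square$

## §2 A sentence characterizing the natural numbers

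In this section we reduce 0.1 to statements about colourings. No forcing is used.

**2.1 Definition.** The vocabulary consists of $<$, unary predicates $U,N$, constants $0,1$, and binary function symbols $+,\cdot,e,d,\ell$. Let $\varphi$ be the first order sentence saying:

(i) $<$ linearly orders the universe, and for each $y$ the map $x\mapsto e(x,y)$ is one-to-one from $\{x:x<y\}$ into $U$;

(ii) $N\subseteq U$, and $(N,<,+,\cdot,0,1)$ is the non-negative part of a discretely ordered commutative ring (the finite theory $\mathrm{PA}^-$);

(iii) $d$ is symmetric, has values in $N$, and satisfies both inequalities of 1.4(1) on all triples $x<y<z$;

(iv) $\ell$ has values in $U$, and if $n\in N$, $x\ne y$ and $d(x,y)\le n$, then $\ell(x,n)\ne\ell(y,n)$.

Let $\sigma$ be $\varphi\wedge Qx\,(x=x)\wedge\neg Qx\,U(x)$.

By (i), a model of $\varphi$ has cardinality at most $|U|^+$. So if $\aleph_\alpha=\lambda^+$, the models of $\sigma$ in $\mathcal L(Q_\alpha)$ are exactly the $(\lambda^+,\lambda)$-models of $\varphi$.

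**2.2 Lemma.** *Let $\lambda$ be a singular strong limit cardinal of cofinality $\omega$.*

1. *If $\lambda^+$ has a special metric colouring, then $\varphi$ has a $(\lambda^+,\lambda)$-model.*
2. *If $\varphi$ has a $(\lambda^+,\lambda)$-model in which $N$ is nonstandard, then $\lambda^+$ has an unbounded ultrametric colouring.*

*Proof.* (1) Take the universe $\lambda^+$ with $U=\lambda$ and $N=\omega$. Interpret $d$ by the colouring and $\ell$ by a witness that it is special.

(2) Proper initial segments of the model have cardinality at most $\lambda$, so there is an increasing sequence $\langle x_\xi:\xi<\lambda^+\rangle$. Let $\mu$ be the cofinality of $(N,<)$, and let $\langle n_i:i<\mu\rangle$ be increasing and cofinal in $N$, with $n_0>0$. Since $\mu$ is regular and $|N|\le\lambda$, we have $\mu<\lambda$.

We first show that $\mu=\omega$. Suppose not, and write $U=\bigcup_{k<\omega}U_k$ with $|U_k|<\lambda$. For each $\xi$, the function $i\mapsto\ell(x_\xi,n_i)$ maps some unbounded subset of $\mu$ into a single $U_k$. As $\lambda$ is a strong limit, there are at most $\lambda$ partial functions from $\mu$ into one of the sets $U_k$. Hence there are $\xi\ne\zeta$ with $\ell(x_\xi,n_i)=\ell(x_\zeta,n_i)$ for unboundedly many $i$. This contradicts (iv) once $n_i\ge d(x_\xi,x_\zeta)$.

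Now fix $b\in N$ above all standard numbers. For $k<\omega$ let
$$I_k=\{a\in N: a\le m\cdot n_k\text{ for some standard }m\}.$$
These initial segments increase with $k$ and cover $N$. Each is closed under addition, and $I_k$ is bounded by $b\cdot n_k$. Define
$$\rho(\xi,\zeta)=\min\{k:d(x_\xi,x_\zeta)\in I_k\}.$$
By (iii) and closure under addition, $\rho$ is ultrametric. If $\rho\le k$ on $[A]^2$, then by (iv) the map $\xi\mapsto\ell(x_\xi,b\cdot n_k)$ is one-to-one from $A$ into $U$. So $|A|\le\lambda$, and $\rho$ is unbounded. $\square$

**2.3 Conclusion.** *Assume GCH, and let $\lambda$ be singular of cofinality $\omega$. Suppose $\lambda^+$ has a special metric colouring and no unbounded ultrametric colouring. Then (a)–(d) of 0.1 hold for $\lambda$.*

*Proof.* (a) follows from 2.2.

(b) Let $c$ be a new constant. Every finite subset of $\{\varphi,N(c)\}\cup\{\underline n<c:n<\omega\}$ has a $(\lambda^+,\lambda)$-model, and by (a) the whole set has none. For $\mathcal L(Q_\alpha)$ replace $\varphi$ by $\sigma$.

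(c) Let $\psi(X)$ be an arithmetic sentence with an extra predicate $X$. Then $\forall X\,\psi(X)$ is true if and only if $\sigma\to\psi^N(X)$ is valid.

(d) By 1.2(1) and 1.3, $h(\mathcal L(Q_{\alpha+1}))=\beth_\omega(\lambda^+)=\lambda^{+\omega}$. Now relativize $\sigma$ to a new predicate $K$, and add a binary relation $\varepsilon$ and a rank function into $N$. Say that the elements of rank $0$ are those of $K$. Say also that every other element is determined by its $\varepsilon$-members, all of which have smaller rank. In any model, $|K|=\lambda^+$ and $N$ is standard. So the largest models of this sentence have cardinality exactly $\beth_\omega(\lambda^+)=\lambda^{+\omega}$, and $h(\mathcal L(Q_\alpha))>\lambda^{+\omega}$. $\square$

## §3 Forcing special metric colourings

From now on we work over a model $W$ as in 1.5. We assume global choice, which is conservative over ZFC. Let $\Lambda$ be the class of singular cardinals of cofinality $\omega$. For $\lambda\in\Lambda$ fix an increasing sequence $\langle\lambda_n:n<\omega\rangle$ of uncountable cardinals with supremum $\lambda$.

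**3.1 Definition.**

1. $F_\lambda$ is the set of functions $g:\delta\to\omega$, $\delta<\lambda^+$, such that
$$|\{\xi:g(\xi)\le n\}|\le\lambda_n\qquad\text{for all }n<\omega.$$
2. A *condition* $p$ assigns to each $\lambda\in\Lambda$ a function $p(\lambda)\in F_\lambda$. We require that $\{\lambda:p(\lambda)\ne\emptyset\}$ is a set whose part below each inaccessible cardinal is bounded in that cardinal.
3. $\mathbb E$ is the class of conditions, ordered by: $q\le_E p$ if $q(\lambda)\supseteq p(\lambda)$ for all $\lambda$.
4. $\mathbb Q$ is the same class, preordered by: $q\le_Q p$ if for every $\lambda$ we have $\operatorname{dom}q(\lambda)\supseteq\operatorname{dom}p(\lambda)$ and $|q(\lambda)-p(\lambda)|$ is bounded on $\operatorname{dom}p(\lambda)$. The bound may depend on $\lambda$.
5. $p\sim q$ means that $p\le_Q q$ and $q\le_Q p$.
6. If $q\le_Q p$, then $p*q$ is obtained from $q$ by overwriting each $q(\lambda)$ with $p(\lambda)$ on $\operatorname{dom}p(\lambda)$.

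We shall force with $\mathbb Q$. The order $\mathbb E$ is auxiliary.

**3.2 Claim.**

1. *If $q\le_Q p$, then $p*q$ is a condition, $p*q\le_E p$ and $p*q\sim q$. Hence the identity is a projection from $\mathbb E$ onto $\mathbb Q$.*
2. *$\mathbb E$ is separative. Every directed subset of $\mathbb E$ of cardinality at most $\aleph_1$ has a lower bound, its coordinatewise union.*
3. *For $\lambda\in\Lambda$ and $\delta<\lambda^+$, every condition has a $\le_E$-extension $p$ with $\delta\subseteq\operatorname{dom}p(\lambda)$.*

*Proof.* Since $\lambda_0\ge\aleph_1$, the bounds in 3.1(1) survive unions of at most $\aleph_1$ sets. So do the requirements on domains and supports. This gives (1) and the second part of (2). Separativity holds because any member of $F_\lambda$ can be extended by one point with an arbitrary value. For (3), split the new arguments into sets $X_n$ with $|X_n|\le\lambda_n$, and give the value $n$ on $X_n$. $\square$

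For regular $\chi$, restriction to the coordinates below and above $\chi$ gives $\mathbb Q=\mathbb Q_{<\chi}\times\mathbb Q_{>\chi}$. Let $G$ be $\mathbb Q$-generic over $W$.

**3.3 Lemma.** *$W[G]$ satisfies ZFC + GCH and has the same cofinalities as $W$. For regular $\chi$ we have $|\mathbb Q_{<\chi}|\le\chi$, and every $\chi$-sequence of ordinals in $W[G]$ belongs to $W[G_{<\chi}]$.*

*Proof.* We have $|F_\lambda|=\lambda^+$. So $|\mathbb Q_{<\chi}|\le\chi$, by GCH if $\chi$ is a successor and by the support requirement if $\chi$ is inaccessible.

For $\lambda\in\Lambda$ above $\chi$, let $k(\lambda)$ be least with $\lambda_{k(\lambda)}\ge\chi$. Let $\mathbb E^\chi$ consist of the $p\in\mathbb Q_{>\chi}$ such that all values of each $p(\lambda)$ are at least $k(\lambda)$. It is closed under unions of $\le_E$-descending sequences of length at most $\chi$.

Any $q\in\mathbb Q_{>\chi}$ is equivalent to some $q'\in\mathbb E^\chi$: in each coordinate, raise the values below $k(\lambda)$ to $k(\lambda)$. If also $q\le_Q p\in\mathbb E^\chi$, then $p*q'$ is in $\mathbb E^\chi$, extends $p$ in $\le_E$, and is equivalent to $q$.

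Given dense open classes $D_i\subseteq\mathbb Q$ for $i<\chi$, we can therefore run a recursion of length $\chi$ in $\mathbb E^\chi$, treating each pair in $\chi\times\mathbb Q_{<\chi}$ once. It yields, below any given member of $\mathbb Q_{>\chi}$, a condition $r$ such that every set $\{a\in\mathbb Q_{<\chi}:(a,r)\in D_i\}$ is dense. This is the property used in Easton's argument for class products ([J, Ch. 15]). It implies that $W[G]\models\mathrm{ZFC}$ and that all $\chi$-sequences of ordinals lie in $W[G_{<\chi}]$.

If a regular $\nu$ acquired cofinality $\chi<\nu$, it would do so by forcing with $\mathbb Q_{<\chi}$, which is too small. Counting $\mathbb Q_{<\chi}$-names gives $2^\chi=\chi^+$ for regular $\chi$. For singular $\nu$ it follows that $2^\nu=\nu^{\operatorname{cf}\nu}$, and counting $\mathbb Q_{<\operatorname{cf}\nu}$-names shows that this is $\nu^+$. $\square$

**3.4 Lemma.** *In $W[G]$, for every $\lambda\in\Lambda$ there is a special metric colouring of $\lambda^+$.*

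*Proof.* For $\zeta<\lambda^+$ choose $p\in G$ with $\zeta\subseteq\operatorname{dom}p(\lambda)$. Define $f_\zeta:\zeta+1\to\omega$ by $f_\zeta\restriction\zeta=p(\lambda)\restriction\zeta$ and $f_\zeta(\zeta)=0$. Any two members of $G$ have a common $\le_Q$-extension, so for $\xi<\zeta$ the number
$$d(\xi,\zeta)=\sup_{\gamma\le\xi}|f_\xi(\gamma)-f_\zeta(\gamma)|$$
is finite. The triangle inequality on arguments $\gamma\le\xi$ shows that $d$ is metric.

Taking $\gamma=\xi$ gives $d(\xi,\zeta)\ge f_\zeta(\xi)$. Thus $\{\xi<\zeta:d(\xi,\zeta)\le n\}$ has cardinality at most $\lambda_n<\lambda$. By recursion on $\zeta$, choose $\ell(\zeta,n)<\lambda$ different from $\ell(\xi,n)$ for all $\xi$ in this set. $\square$

## §4 No unbounded ultrametric colouring is added

**4.1 Lemma.** *In $W[G]$, for no $\lambda\in\Lambda$ is there an unbounded ultrametric colouring of $\lambda^+$.*

*Proof.* Fix $\lambda$ and let $\kappa=\lambda^+$. By 3.3, a counterexample would belong to $W[G_{<\kappa}]$. So for the rest of the proof $\mathbb Q$ and $\mathbb E$ denote the restrictions to the coordinates $\le\lambda$. They have cardinality $\kappa$, Claim 3.2 holds for them, and $\mathbb Q$ keeps $\kappa$ regular. Suppose
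$$p_*\Vdash_{\mathbb Q}\text{“}\dot\rho\text{ is an unbounded ultrametric colouring of }\kappa\text{”}.$$
Let $\mathbb S$ be given by 1.5 for $\mathbb E$ and $\kappa$. Through the projection in 3.2(1), we may also read $\dot\rho$ as an $\mathbb E\times\mathbb S$-name.

**4.1A Claim.** *In $\mathbb E\times\mathbb S$, the condition $(p_*,1)$ forces that $\dot\rho$ is bounded on $[B]^2$ for some unbounded $B\subseteq\kappa$.*

*Proof.* Let $E\times H$ be generic with $p_*\in E$, let $\rho$ be the value of $\dot\rho$, and let $j:W\to M$ be as in 1.5. In $M$ the set $j[\kappa]$ has cardinality $\aleph_1$ and $j(\kappa)$ is a larger regular cardinal. So $\delta=\sup j[\kappa]<j(\kappa)$.

By 3.2(2) in $M$, the directed set $j[E]$ has a lower bound in $j(\mathbb E)$. By 3.2(1) and (2) in $M$, we can extend it to a condition $q$ which decides, in $j(\mathbb Q)$, the values of $j(\dot\rho)$ on all pairs from $j[\kappa]\cup\{\delta\}$. Call these values $\rho^*$. They satisfy the ultrametric inequalities, since $q$ extends $j(p_*)$. Also $\rho^*(j(\xi),j(\zeta))=\rho(\xi,\zeta)$, since some member of $E$ decides $\dot\rho(\xi,\zeta)$ in $\mathbb Q$.

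As $\mathbb E\times\mathbb S$ is $\sigma$-closed, $\kappa$ has uncountable cofinality in $W[E\times H]$. So for some $m$ the set $B=\{\xi:\rho^*(j(\xi),\delta)\le m\}$ is unbounded in $\kappa$. By the second inequality, $\rho\le m$ on $[B]^2$. $\square_{4.1A}$

Fix $x_*\le(p_*,1)$, $m<\omega$ and a name $\dot B$ such that $x_*$ forces that $\dot B$ is unbounded in $\kappa$ and $\dot\rho\le m$ on $[\dot B]^2$. Below, $x,y,z$ range over conditions of $\mathbb E\times\mathbb S$ extending $x_*$. Write $x=(p_x,s_x)$ and
$$B(x)=\{\xi:x\Vdash\xi\in\dot B\}.$$
Since every $\le_Q$-extension of $p_x$ is equivalent to a $\le_E$-extension, we have

$$(*)\qquad\text{if }\xi\ne\zeta\text{ belong to }B(x),\text{ then }p_x\Vdash_{\mathbb Q}\dot\rho(\xi,\zeta)\le m.$$

Write $x\sim x'$ for $p_x\sim p_{x'}$. Equivalent conditions force the same statements about $\dot\rho$ in $\mathbb Q$, but they may say different things about $\dot B$. If $y\le x$, the *new values* of $y$ in coordinate $\mu$ are the values of $p_y(\mu)$ outside $\operatorname{dom}p_x(\mu)$.

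Suppose $z_0,\dots,z_R$ are pairwise equivalent and $y\le z_i$. Replace $z_i$ by $y$, and every other $z_k$ by $(p_{z_k}*p_y,\ s_{z_k})$. The resulting conditions extend the old ones, are pairwise equivalent, and all have the same new values. We call this a *simultaneous extension*.

Suppose $x\sim x'$. Say that $(y,y')$ is an *$n$-extension* of $(x,x')$ if:

- $y\le x$, $y'\le x'$ and $y\sim y'$;
- in every coordinate $\mu<\lambda_n$, the new values of $y$ and $y'$ are equal;
- in coordinate $\lambda$, their new values differ by at most $1$ at each argument.

A simultaneous extension of an $n$-extension of $(x,x')$ is again an $n$-extension of $(x,x')$.

**4.1B Claim.** *If $x\sim x'$ and $n<\omega$, there are an $n$-extension $(y,y')$ of $(x,x')$ and distinct ordinals $\xi\in B(y)$, $\xi'\in B(y')$ such that $p_y\Vdash_{\mathbb Q}\dot\rho(\xi,\xi')>n$.*

*Proof.* **Step 1.** We find $y_0,y_1\le x$ and distinct $\xi_0\in B(y_0)$, $\xi_1\in B(y_1)$ such that:

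- $y_0\sim y_1$;
- $p_{y_0}$ and $p_{y_1}$ agree in all coordinates below $\lambda_n$;
- $p_{y_0}\Vdash_{\mathbb Q}\dot\rho(\xi_0,\xi_1)>n$.

Let $G'$ be $\mathbb Q$-generic over $W$ with $p_x\in G'$. By 3.2(1) and density, there are unboundedly many $\xi<\kappa$ such that $\xi\in B(y)$ for some $y\le x$ with $p_y\in G'$. Conditions have at most $\lambda_n^+<\kappa$ restrictions to the coordinates below $\lambda_n$, and $\kappa$ is regular in $W[G']$. So on an unbounded set of such $\xi$ we may take the same restriction for all the witnesses $p_y$.

The colouring $\dot\rho^{G'}$ is unbounded, so this set contains $\xi_0,\xi_1$ of colour greater than $n$. Let $y_0,y_1$ be their witnesses. Take $q\in G'$ which forces this inequality and is $\le_Q$-below both $p_{y_0}$ and $p_{y_1}$. Replacing $p_{y_e}$ by $p_{y_e}*q$ for $e=0,1$ gives the required conditions.

**Step 2.** We join $y_0$ to $y_1$ by a path. Let $g=p_{y_0}(\lambda)$ and $g'=p_{y_1}(\lambda)$, and choose an even $R\ge2$ with $|g-g'|\le R$ everywhere. For $i\le R$, let $g_i(\gamma)$ be the integer nearest to $g'(\gamma)$ in the interval $[g(\gamma)-i,\ g(\gamma)+i]$. Then
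$$g_0=g,\qquad g_R=g',\qquad |g_i-g_{i+1}|\le1.$$
Each $g_i$ extends $p_x(\lambda)$. It belongs to $F_\lambda$ because $g_i\ge\min(g,g')$.

Let $r_i$ be $p_{y_0}$ with coordinate $\lambda$ replaced by $g_i$. Put $z_0=y_0$, $z_R=y_1$, and for $0<i<R$,
$$z_i=\begin{cases}(r_i,\ s_x)&\text{if $i$ is even},\\ (p_{x'}*r_i,\ s_{x'})&\text{if $i$ is odd}.\end{cases}$$
The $z_i$ are pairwise equivalent. Any two consecutive ones, with the one of even index written first, form an $n$-extension of $(x,x')$.

**Step 3.** By $R-1$ simultaneous extensions, arrange that there are $\zeta_i\in B(z_i)$ for $0<i<R$ with
$$\max(\xi_0,\xi_1)<\zeta_1<\dots<\zeta_{R-1}.$$
Put $\zeta_0=\xi_0\in B(z_0)$ and $\zeta_R=\xi_1\in B(z_R)$. By one more simultaneous extension, arrange that the $p_{z_i}$ decide $\dot\rho$ on all pairs from $\{\zeta_0,\dots,\zeta_R\}$. Being equivalent, they decide the same values, which we denote by $\rho$.

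Suppose $\rho(\zeta_i,\zeta_{i+1})\le n$ for all $i<R$. The first ultrametric inequality, applied repeatedly, gives $\rho(\xi_0,\zeta_{R-1})\le n$. We also have $\rho(\xi_1,\zeta_{R-1})\le n$, and $\zeta_{R-1}$ is above both $\xi_0$ and $\xi_1$. The second inequality now gives $\rho(\xi_0,\xi_1)\le n$, contrary to Step 1.

So $\rho(\zeta_i,\zeta_{i+1})>n$ for some $i$. The conditions $z_i,z_{i+1}$, in the appropriate order, are as required. $\square_{4.1B}$

We now finish the proof of 4.1. Start with $x_0=x'_0=x_*$. By 4.1B choose successively an $n$-extension $(x_{n+1},x'_{n+1})$ of $(x_n,x'_n)$, and ordinals $\xi_n\in B(x_{n+1})$ and $\xi'_n\in B(x'_{n+1})$, such that
$$(**)\qquad p_{x_{n+1}}\Vdash_{\mathbb Q}\dot\rho(\xi_n,\xi'_n)>n.$$
Let $y$ and $y'$ be lower bounds of the two sequences, with $p_y=\bigcup_n p_{x_n}$ and $p_{y'}=\bigcup_n p_{x'_n}$ coordinatewise.

We check that $y\sim y'$. In coordinate $\lambda$ the two functions differ by at most $1$. Given a coordinate $\mu<\lambda$, choose $n$ with $\mu<\lambda_n$. From stage $n$ on, both sides receive the same new values in coordinate $\mu$. So the difference there is bounded by the difference between $p_{x_n}(\mu)$ and $p_{x'_n}(\mu)$.

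By three simultaneous extensions of $y,y'$, arrange that:

- some $\zeta\in B(y)$ is above all the $\xi_n$ and $\xi'_n$;
- some $\zeta'\in B(y')$ is above $\zeta$;
- $p_y\Vdash_{\mathbb Q}\dot\rho(\zeta,\zeta')=k$ for some $k<\omega$.

Let $n=\max(k,m)$. By $(*)$ and $y\sim y'$, the condition $p_y$ forces both $\dot\rho(\xi_n,\zeta)\le m$ and $\dot\rho(\xi'_n,\zeta')\le m$. By the first inequality it forces $\dot\rho(\xi_n,\zeta')\le n$. By the second it then forces $\dot\rho(\xi_n,\xi'_n)\le n$. This contradicts $(**)$. $\square_{4.1}$

**4.2 Conclusion.** *Theorem 0.1 holds.*

*Proof.* If a supercompact cardinal is consistent, it is consistent together with GCH [Me]. Form $W$ as in 1.5 and $W[G]$ as in §3. By 3.3, GCH holds in $W[G]$, and $\Lambda$ is still the class of singular cardinals of cofinality $\omega$. By 3.4 and 4.1, every $\lambda\in\Lambda$ satisfies the hypothesis of 2.3. $\square$

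**4.3 Concluding Remarks.**

1. By 1.2 and 1.3, GCH implies $h(\mathcal L(Q_{\omega+2}))\le h(\mathcal L(Q_{\omega+1}))$, with equality if $V=L$. By 0.1(d) the inequality may be strict. So, relative to a supercompact cardinal, GCH puts no further restriction on the order of these two Hanf numbers.

2. Under GCH, each of (a)–(d) implies that $\square_\lambda$ fails, by 1.2(2) and 1.3. Steel [St] showed that the failure of $\square_\lambda$ at a singular strong limit cardinal implies determinacy in $L(\mathbb R)$. We do not know the exact consistency strength.

3. The method does not apply to $\lambda$ above a strongly compact cardinal. There $\lambda^+$ carries a uniform countably complete ultrafilter, and the second inequality then shows that no metric colouring is unbounded. We do not know whether $(\lambda^+,\lambda)$ can be incompact in that situation.

4. If $\aleph_\alpha$ is the successor of a singular cardinal of uncountable cofinality, GCH makes $\mathcal L(Q_\alpha)$ countably compact. We do not know whether it also makes it axiomatizable.
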